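\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\rv}{\mathrm{v}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
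\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}
\newtheorem{question}[equation]{Question}

\begin{document}

\title[Codimension $4$ without noncollapsing]{The Codimension $4$ Theorem without Noncollapsing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Riemannian $n$-manifolds with bounded Ricci curvature, and their measured Gromov--Hausdorff limits, without a lower bound on volume. We prove that in any such limit, the singular points at which the limit measure has full dimension $n$ form a set of codimension at least $4$. For noncollapsed limits this is the theorem of Cheeger and Naber. The extension comes from an $\epsilon$-regularity theorem whose constant depends only on the dimension. It follows that for $q<2$ the $L^q$ norm of the curvature on a unit ball is bounded by a fixed power of the reciprocal of its volume. In dimension $4$ we reach $q=2$ and obtain a polynomial form of Anderson's finiteness conjecture: if $|\Ric_{M^4}|\le 3$ and $\diam(M)\le D$, then $b_2(M)\le C(D)\Vol(M)^{-N}$ with $N$ universal.
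\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{s:intro}

This paper deals with complete pointed Riemannian manifolds $(M^n,g,p)$, $n\ge4$, for which
\begin{equation}\label{e:ric}
|\Ric_{M^n}|\le n-1 ,
\end{equation}
and with their measured Gromov--Hausdorff limits
\begin{equation}\label{e:limit}
(M_j^n,d_j,\nu_j,p_j)\longrightarrow (X,d,\nu,p),\qquad \nu_j=\Vol/\Vol(B_1(p_j)).
\end{equation}
The regularity theory of these spaces has been built on the noncollapsing hypothesis
\begin{equation}\label{e:vol}
\Vol(B_1(p))\ge \rv>0 .
\end{equation}
Our purpose is to remove this hypothesis from the codimension $4$ theorem, and to show that the resulting estimates degenerate at most polynomially as $\rv\to0$.

Under \eqref{e:vol}, and following the work of Anderson \cite{An90}, Cheeger--Colding \cite{CC96,CC97} and Cheeger--Colding--Tian \cite{CCT}, Cheeger and Naber \cite{CN15} proved that $X$ is smooth outside a closed set of codimension $4$. They deduced a priori $L^q$ bounds on the curvature for $q<2$. In dimension $4$ they obtained an $L^2$ bound and proved Anderson's finiteness conjecture \cite{An94}. Jiang and Naber \cite{JN} then established the $L^2$ bound in every dimension. All of these constants come from compactness arguments at a fixed value of $\rv$, which give no information on their dependence on $\rv$.

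For collapsed spaces, the $\epsilon$-regularity theorems known to us carry an additional hypothesis. Cheeger and Tian \cite{CT} work in dimension $4$ and assume that $\int|\Rm|^2$ is small. Naber and Zhang \cite{NZ} impose a condition on the local fundamental group. Without such hypotheses, the topology of a collapsing sequence can be unbounded \cite{An92}, even for positive Einstein $4$-manifolds \cite{Oz}.

To state the main result, let $\cS\subseteq X$ be the set of points which have no neighborhood isometric to a $C^{1,\alpha}$ Riemannian $n$-manifold, and put
\[
\dim_\nu(x)=\limsup_{r\to0}\frac{\log\nu(B_r(x))}{\log r}.
\]
The Bishop--Gromov inequality gives $\dim_\nu(x)\le n$.

\begin{theorem}\label{t:codim4}
Let $(X,d,\nu,p)$ be any limit \eqref{e:limit} of manifolds satisfying \eqref{e:ric}. Then the set $\{x\in\cS:\dim_\nu(x)=n\}$ has Hausdorff dimension at most $n-4$.
\end{theorem}

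For a noncollapsed limit, $\dim_\nu\equiv n$ and this is the theorem of \cite{CN15}. For a collapsed limit, $\cS=X$, and the theorem says that the collapse is visible in the infinitesimal behavior of $\nu$ outside a set of codimension $4$. The bound is sharp in both cases; see Example \ref{x:ale}.

Theorem \ref{t:codim4} rests on the following $\epsilon$-regularity theorem. Splitting maps and the harmonic radius $r_h$ are recalled in Section \ref{s:background}.

\begin{theorem}[$\epsilon$-regularity]\label{t:eps}
There exists $\epsilon=\epsilon(n)>0$ with the following property. Suppose that $|\Ric_{M^n}|\le\epsilon$ and that
\begin{enumerate}
\item $\Vol(B_{20}(p))\ge(1-\epsilon)\,2^n\,\Vol(B_{10}(p))$;
\item there is an $\epsilon$-splitting map $u:B_{10}(p)\to\R^{n-3}$.
\end{enumerate}
Then $r_h(p)\ge1$.
\end{theorem}

In the corresponding theorem of \cite{CN15}, $\epsilon$ depends on $\rv$. Here only a ratio of volumes appears in the hypotheses, and a lower volume bound is part of the conclusion. This uniformity gives polynomial estimates. We write $T_r(A)$ for the $r$-neighborhood of a set $A$.

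\begin{theorem}\label{t:est}
For every $q<2$ there exist $C=C(n,q)$ and $N=N(n,q)$ such that if $M^n$ satisfies \eqref{e:ric} and \eqref{e:vol} with $\rv\le1$, then for $0<r\le1$,
\begin{gather}
\Vol\big(T_r(\{x\in B_1(p):r_h(x)\le r\})\big)\le C\rv^{-N}r^{2q},\label{e:tube}\\
\fint_{B_1(p)}|\Rm|^q\le C\rv^{-N}.\label{e:Lq}
\end{gather}
\end{theorem}

In dimension $4$ we obtain the scale invariant estimate as well.

\begin{theorem}\label{t:four}
There are universal constants $C$ and $N$ such that if $|\Ric_{M^4}|\le3$ and $\Vol(B_1(p))\ge\rv$ with $0<\rv\le1$, then
\[
\int_{B_1(p)}|\Rm|^2\le C\rv^{-N}.
\]
\end{theorem}

\begin{corollary}\label{c:four}
With $C$ and $N$ as above, after enlarging $C$:
\begin{enumerate}
\item A closed $4$-manifold with $|\Ric|\le3$ and diameter at most $D$ satisfies $b_2(M)\le C(D)\Vol(M)^{-N}$.
\item A complete Ricci flat $4$-manifold satisfies
\[
\int_{B_r(p)}|\Rm|^2\le C\big(r^4/\Vol(B_r(p))\big)^N\qquad\text{for all }r>0.
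\]
In particular, its curvature energy grows at most polynomially in $r$.
\item A Ricci flat ALE $4$-manifold with group $\Gamma$ at infinity has Euler characteristic at most $C|\Gamma|^N$.
\end{enumerate}
\end{corollary}

\begin{remark}
Some negative power of $\rv$ is necessary in Theorems \ref{t:est} and \ref{t:four}; see subsection \ref{ss:examples}. We do not find the best exponents. Ours are not explicit, since $\epsilon(n)$ is obtained by contradiction, using \cite{CN15} as an input. For $n>4$ we do not obtain polynomial dependence at the endpoint $q=2$ of \cite{JN}.
\end{remark}

The paper is organized as follows. Section \ref{s:background} contains background, two preliminary lemmas and examples. Theorem \ref{t:eps} is proved in Sections \ref{s:level} and \ref{s:eps}. Theorems \ref{t:codim4} and \ref{t:est} are deduced in Section \ref{s:cover}, and the four dimensional results in Section \ref{s:four}. Section \ref{s:open} lists some questions.

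\subsection{Outline of the proof of Theorem \ref{t:eps}}\label{ss:outline}

We must exclude a collapsing sequence which looks like a cone $\R^{n-3}\times C(Z)$ of full volume growth. Hypothesis (1) provides a function $f$ with $\nabla^2f\approx g$. The level surfaces of $w=(u,f)$ then have, in a weak sense, the curvature $K\approx\rho^{-2}$ of the spheres of radius $\rho$ in $\R^3$. On the other hand they are collapsed, so most of them should carry no Euler characteristic. The use of the Gauss--Bonnet formula on level surfaces goes back to \cite{CCT}. The use of collapsed directions to write an Euler form as a divergence is from \cite{CG,CT}.

The difficulty is that $\int K$ is only of the size of the volume, which tends to zero. A very small set of exceptional level surfaces could account for all of it. So it is not enough to find good slices, as in \cite{CN15}. We need an integral identity whose errors are small relative to the volume.

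We obtain one by working at the scale $\ell(x)$ at which a ball about $x$ stops being collapsed. Outside a family of balls with $\sum\ell_i^{n-2}=o(\Vol)$, the theorem of \cite{CN15} shows that $M$ is almost flat at this scale. There the short loops define an almost Killing line field $T$ tangent to the level surfaces, and $K$ is the divergence of a vector field $Y$ built from $T$. No useful bound on $Y$ is available, and two observations replace one.
\begin{enumerate}
\item The field $Y$ is essentially the divergence of the bounded tensor $T\otimes T$. Hence its flux into the exceptional balls is controlled by the Hessian of a cutoff function.
\item The map $w$ may degenerate gradually over many scales, and $Y$ may have flux into the degenerate region. The bound on $\Ric(T,T)$ gives a second identity for $Y$. Its difference with the first shows that this flux is negligible.
\end{enumerate}
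The second observation takes the place of the Transformation Theorem of \cite{CN15}.

\section{Background and Preliminaries}\label{s:background}

\subsection{Volume ratios and splitting maps}

Let $V_{-1}(r)$ be the volume of an $r$-ball in hyperbolic $n$-space. Under \eqref{e:ric}, the function
\begin{equation}\label{e:N}
\cN(x,r)=\log\frac{V_{-1}(r)}{\Vol(B_r(x))}
\end{equation}
is nonnegative and nondecreasing in $r$. If $\cN(x,2r)-\cN(x,r)\le\delta$, then $\Vol(B_{2r}(x))\ge(1-\delta)2^n\Vol(B_r(x))$.

We use freely the standard consequences of a lower Ricci bound: volume doubling, the Poincar\'e, Sobolev and mean value inequalities, and the Cheng--Yau gradient estimate. When integrals are replaced by averages, their constants on balls of bounded radius depend only on $n$. The same holds for the cutoff functions of \cite{CC96}. These equal $1$ on $B_r(x)$, are supported in $B_{2r}(x)$, and satisfy $r|\nabla\psi|+r^2|\Delta\psi|\le C(n)$. By Bochner's formula,
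\begin{equation}\label{e:cutoff}
r^2\fint_{B_{2r}(x)}|\nabla^2\psi|\le C(n).
\end{equation}

\begin{definition}
A harmonic map $u:B_r(p)\to\R^k$ is an \emph{$\epsilon$-splitting map} if
\[
\fint_{B_r(p)}\Big(\sum_{a,b}|\la\nabla u^a,\nabla u^b\ra-\delta^{ab}|+r^2|\nabla^2u|^2\Big)\le\epsilon .
\]
\end{definition}

Such a map has bounded gradient on smaller balls. By \cite{CC96}, if the Ricci curvature and $\epsilon$ tend to zero along a sequence, then in the limit a smaller ball is isometric to a ball in a product $\R^k\times X'$, and $u$ converges to the projection. The same holds if $\Delta u$ is a constant tending to zero. Conversely, splitting maps exist whenever a much larger ball is close to a ball in such a product.

\subsection{The noncollapsed theory}

The harmonic radius $r_h(x)$ is the largest $r$ for which $x$ is the center of a harmonic chart of radius $r$ with $|g_{ij}-\delta_{ij}|+r|\partial g_{ij}|\le10^{-3}$. In such a chart, a Ricci bound gives interior $W^{2,q}$ bounds on $g_{ij}$ for all $q<\infty$. Thus for $r\le\min(r_h(x),1)$,
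\begin{equation}\label{e:chart}
\int_{B_{r/2}(x)}|\Rm|^q\le C(n,q)\,r^{n-2q}.
\end{equation}
If $|\Ric|$ is small and $\Vol(B_{10}(x))$ is almost Euclidean, then $r_h(x)\ge1$ \cite{An90,CC97}. We take the following from Cheeger and Naber.

\begin{theorem}[\cite{CN15}]\label{t:CN}
\begin{enumerate}
\item In a limit of manifolds satisfying \eqref{e:ric} and \eqref{e:vol}, the singular set is closed and has dimension at most $n-4$. On its complement the convergence is in $C^{1,\alpha}$, with local $W^{2,q}$ bounds.
\item If $n=4$, then \eqref{e:ric} and \eqref{e:vol} imply $\int_{B_1(p)}|\Rm|^2\le C(\rv)$.
\end{enumerate}
\end{theorem}

\subsection{Almost cones}

The next lemma is a form of the basic estimate of \cite{CC96}. We include a proof because Section \ref{s:four} needs the linear dependence on $\delta$.

\begin{lemma}\label{l:cone}
Let $\delta\le\delta(n)$. Suppose that $|\Ric|\le\delta$ and $\Vol(B_{20}(p))\ge(1-\delta)2^n\Vol(B_{10}(p))$, and put $d=d(p,\cdot)$. Then there is a function $f$ on $B_8(p)$ with $\Delta f=n$, $|\nabla f|\le C(n)$ and
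\begin{equation}\label{e:cone}
\fint_{B_8(p)}\Big(|\nabla^2f-g|^2+\big||\nabla f|^2-d^2\big|+|2f-d^2|\Big)\le C(n)\delta .
\end{equation}
Moreover, for $r\le10$ the ratio of $r^{-n}\Vol(B_r(p))$ to $10^{-n}\Vol(B_{10}(p))$ differs from $1$ by at most $C(n,r)\delta$.
\end{lemma}

\begin{proof}
Write $V(r)=\Vol(B_r(p))$. By Laplacian comparison, $\mu=n+C\delta-\Delta(d^2/2)$ is a nonnegative measure on $B_{20}(p)$. For almost every $r$,
\[
\mu(B_r(p))=(n+C\delta)V(r)-rV'(r).
\]
Divide by $rV(r)$ and integrate over $[10,20]$. This gives $\mu(B_{10}(p))\le C\delta V(10)$. Inserting this bound in the same formula for $r\le 10$ proves the last assertion.

Solve $\Delta f=n$ on $B_{10}(p)$ with $z=d^2/2-f\in H^1_0$. The function $z$ is bounded, and $\Delta z$ is a measure of total variation at most $C\delta V(10)$. Testing against $z$ gives $\fint|\nabla z|^2\le C\delta$. Stampacchia's estimate for measure data \cite{St}, which uses only the Sobolev inequality, gives $\fint(|z|+|\nabla z|)\le C\delta$. These inequalities bound the last two terms in \eqref{e:cone}, even on $B_{10}(p)$. The gradient estimate bounds $|\nabla f|$ on $B_9(p)$. Finally,
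\[
\tfrac12\Delta(|\nabla f|^2-2f)=|\nabla^2f-g|^2+\Ric(\nabla f,\nabla f),
\]
and integration against a cutoff function bounds the first term.
\end{proof}

\subsection{Hessians and curvature}

\begin{lemma}\label{l:curv}
Let $g$ be a smooth metric on $B_4(0)\subset\R^n$ with $A^{-1}\le(g_{ij})\le A$ and $\|g_{ij}\|_{W^{2,2n}}\le A$. Let $w^1,\dots,w^k$, $k\ge n-3$, be functions with constant Laplacians whose gradients have Gram matrix between $A^{-1}$ and $A$. Given constants $|c_a|\le A$, put
\[
\omega=\sum_a\|\nabla^2w^a-c_ag\|_{L^2(B_4)}+\sup|\Ric| .
\]
Then, with $C=C(n,A)$,
\begin{equation}\label{e:curv}
\sum_a\|\nabla^2w^a-c_ag\|_{C^0(B_2)}+\|\Rm\|_{L^{2n}(B_2)}\le C\omega .
\end{equation}
If $\omega$ is small, there are smooth functions $x^1,\dots,x^n$ on $B_1$ with
\begin{equation}\label{e:affine}
|\nabla^2x^i|+|\la\nabla x^i,\nabla x^j\ra-\delta^{ij}|\le C\omega .
\end{equation}
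\end{lemma}

\begin{proof}
Put $b^a=\nabla^2w^a-c_ag$, and let $\Delta_L$ be the Lichnerowicz Laplacian. Since $\Delta w^a$ is constant and $\Delta_Lg=0$, commuting derivatives gives
\[
\Delta_Lb^a=\nabla\Ric*\nabla w^a=\nabla(\Ric*\nabla w^a)+\Ric*\nabla^2w^a .
\]
The curvature is bounded in $L^{2n}$, so interior estimates give $\|b^a\|_{W^{1,2n}(B_2)}\le C\omega$. This bounds $b^a$ in $C^0$. Antisymmetrizing $\nabla b^a$ bounds $\Rm(\cdot,\cdot)\nabla w^a$ in $L^{2n}$. The orthogonal complement of the $\nabla w^a$ has dimension at most $3$, and there a curvature tensor is determined by its Ricci contraction. This proves \eqref{e:curv}.

By Uhlenbeck's theorem \cite{Uh}, there is an orthonormal coframe $\theta^i$ on $B_{3/2}$ whose connection matrix has $W^{1,2n}$ norm at most $C\omega$. Hence $|\nabla\theta^i|+\|d\theta^i\|_{C^{1/2}}\le C\omega$. The Poincar\'e lemma in H\"older spaces gives $\beta^i$ with $d\beta^i=d\theta^i$ and $\|\beta^i\|_{C^1(B_1)}\le C\omega$. Define $x^i$ by $dx^i=\theta^i-\beta^i$.
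\end{proof}

\subsection{Examples}\label{ss:examples}

\begin{example}[Gravitational instantons]\label{x:ale}
There are Ricci flat ALE spaces asymptotic to $\R^4/\Z_k$ with Euler characteristic $k$ \cite{Kr}. After scaling down, their unit balls have volume comparable to $1/k$ and curvature energy comparable to $k$. Thus $N\ge1$ in Theorem \ref{t:four}.

Letting $k\to\infty$ and scaling down sufficiently fast, we obtain as a collapsed limit the cone over a round $2$-sphere, with $\nu(B_r)=r^4$ at the vertex. The product with $\R^{n-4}$ shows that Theorem \ref{t:codim4} is sharp for collapsed limits. It also shows that $n-3$ cannot be replaced by $n-4$ in Theorem \ref{t:eps}.
\end{example}

\begin{example}[Small fibers]
Let $M$ be the product of $\R^{n-4}$ with a fixed Ricci flat K3 surface scaled to volume $\rv$. Then $\fint_{B_1}|\Rm|^q$ is comparable to $\rv^{-q/2}$.
\end{example}

\begin{example}[Thin cones]
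Round off the tip of a two dimensional cone of small angle and take the product with $\R^{n-2}$. This space has $\Ric\ge0$. If the rounding takes place at a very small scale, hypotheses (1) and (2) of Theorem \ref{t:eps} hold at the tip. So Theorems \ref{t:codim4} and \ref{t:eps} require the two-sided Ricci bound.
\end{example}

\section{Level Surfaces at the Noncollapsed Scale}\label{s:level}

Suppose that Theorem \ref{t:eps} is false. Then there is a sequence $(M_j,p_j,u_j)$ which satisfies its hypotheses with $\epsilon_j\to0$ and has $r_h(p_j)<1$. In this section and the next we suppress the index $j$. The symbol $o(\cdot)$ refers to $j\to\infty$, and constants are independent of $j$. Put $V=\Vol(B_1(p))$.

\subsection{Reduction to the collapsed case}

Suppose that $V$ stays bounded below along a subsequence. The limit space splits off $\R^{n-3}$ near its base point. If that point were singular, the singular set would have dimension at least $n-3$, contrary to Theorem \ref{t:CN}. So it is regular. By Lemma \ref{l:cone} and volume convergence, the volume ratio of the limit is constant for radii up to $10$, and is therefore Euclidean. Hence $r_h(p_j)\ge1$ for large $j$, a contradiction. From now on,
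\[
V\to0 .
\]

Normalize $u(p)=0$, take $f$ from Lemma \ref{l:cone}, and put
\[
w=(u^1,\dots,u^{n-3},f),\qquad s=2f-|u|^2 .
\]
Let $G$ be the Gram matrix of the gradients of $w$. In the model $\R^{n-3}\times\R^3$, this matrix is
\[
G_0=\begin{pmatrix}I&u\\ u^t&2f\end{pmatrix},\qquad\det G_0=s .
\]
We collect all errors in the function
\[
h=|\nabla^2u|+|\nabla^2f-g|+|G-G_0| .
\]
Then $|\nabla(G-G_0)|\le Ch$, and
\begin{equation}\label{e:h}
\int_{B_5(p)}h^2=o(V).
\end{equation}
Only the entries $\la\nabla f,\nabla u^a\ra-u^a$ of $G-G_0$ require comment. By the Poincar\'e inequality they are close in $L^2$ to constants. These constants tend to zero, because $u$ and $\nabla f$ are small on average near $p$.

Since $f$ is Lipschitz, \eqref{e:cone} also shows that $2f-d^2\to0$ uniformly on $B_5(p)$. On the set
\[
\Omega=\{x\in B_3(p):s(x)>1/4\}
\]
define $J=\det G/s$. Then
\begin{equation}\label{e:J}
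|J-1|+|\nabla J|\le Ch .
\end{equation}

Where $J\ge1/8$, the matrix $G$ is bounded above and below, and the level sets of $w$ are surfaces. Vectors tangent to them will be called \emph{vertical}, and vectors orthogonal to them \emph{horizontal}. We write $\cV$ for the vertical plane field. The symbols $\nabla^v$, $\dv^v$ and $K$ denote the intrinsic connection, divergence and Gauss curvature of the level surfaces.

\subsection{Good points}

For $x\in\Omega$, let $\ell(x)$ be the largest radius with $\cN(x,\ell(x))=\log2$. Since $V\to0$, we have $\sup\ell=o(1)$. For each $j$, the function $\ell$ has a positive lower bound. Given $\epsilon_0>0$, call $x\in\Omega$ \emph{exceptional} if
\begin{equation}\label{e:exceptional}
\int_{B_{\ell(x)/\epsilon_0}(x)}h^2\ge\epsilon_0\,\ell(x)^{n-2}.
\end{equation}
Call $x$ \emph{good} if it is not exceptional and $J(x)\ge1/2$.

Let $\cF$ be the family of pointed complete flat surfaces $F=\R^2/\Gamma$ for which the unit ball in $\R^{n-2}\times F$ has half the Euclidean volume. This family is compact. Every element of $\Gamma$ is a translation or a glide reflection. The shortest nontrivial translation in $\Gamma$ has length between $c(n)$ and $4$.

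\begin{lemma}\label{l:model}
Given $R,\tau>0$, there exists $\epsilon_0>0$ such that the following holds for large $j$ and every good point $x$. After rescaling so that $\ell(x)=1$, the ball $B_R(x)$ is $\tau$-close in $C^{1,\alpha}$, with bounded $W^{2,2n}$ norm, to a ball in $\R^{n-2}\times F$ for some $F\in\cF$. Moreover, $(w-w(x))/\ell(x)$ is $\tau$-close in $C^2$ to an invertible linear function of the first factor, whose norm and inverse are uniformly bounded.
\end{lemma}

\begin{proof}
Otherwise there is a sequence of counterexamples with $\epsilon_0\to0$ and $j\to\infty$. The rescaled manifolds are noncollapsed, and their Ricci curvature tends to zero. The rescaled maps have bounded gradients and constant Laplacians tending to zero. Their Hessians tend to zero in $L^2$ on every ball. So their Gram matrices converge in $L^1_{\rm loc}$ to a constant matrix.

For every linear combination $z$ of the components, Bochner's formula gives $\Delta|\nabla z|^2\ge-o(1)$. By the mean value inequality, the constant matrix dominates the limit of $G(x)$. Hence it is positive definite, and the limit space splits as $\R^{n-2}\times F$.

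By Theorem \ref{t:CN}, this space has no singular points. Thus it is smooth and Ricci flat, $F$ is flat, and the convergence is in $C^{1,\alpha}$. Volume convergence gives $F\in\cF$, and Schauder estimates give the $C^2$ convergence of the maps. This is a contradiction.
\end{proof}

\subsection{The line field}

Where the level surfaces look like long cylinders, we use their short loops to construct a line field. Where they are small closed surfaces, there may be no preferred direction, and we solve a Poisson equation instead. The function $\varrho$ below interpolates between the two cases.

\begin{proposition}\label{p:local}
If $\epsilon_0=\epsilon_0(n)$ is small, then for large $j$ there are an open set $\cU\subset B_4(p)$ containing the good points, a function $Q\ge1$ with $\int_\cU Q^2\le CV$, and a locally Lipschitz function $\varrho:\cU\to[0,1]$ with the following properties.
\begin{enumerate}
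\item On $\cU$, the matrix $G$ is bounded below, $\nabla^v\varrho=0$, and $|\nabla\varrho|\le CQ$.
\item Near $\operatorname{supp}\varrho$ there is a smooth unit vertical field $T$, defined up to sign. If $T'$ is a unit vertical vector orthogonal to $T$, and $Z$ is a unit horizontal vector, then
\begin{equation}\label{e:T}
|\la\nabla_{T'}T,T'\ra|+|\la\nabla_ZT,T'\ra|\le CQ .
\end{equation}
\item Near $\operatorname{supp}(1-\varrho)$ there is a smooth vertical field $Y_0$ with $\dv^vY_0=K$ and $\int_{\{\varrho<1\}}|Y_0|^2\le CV$.
\end{enumerate}
\end{proposition}

The estimate \eqref{e:T} omits the geodesic curvature $\la\nabla_TT,T'\ra$. On a thin flat cone, this quantity is not controlled by $h$.

\begin{proof}
The constant $R$ is fixed in Step 1. We then apply Lemma \ref{l:model} with radius $10R$ and with $\tau$ small.

Choose finitely many good points $x_\alpha$, with $\ell_\alpha=\ell(x_\alpha)$, such that the balls $B_\alpha=B_{c\ell_\alpha}(x_\alpha)$ cover the good points and the balls $B_{c\ell_\alpha/5}(x_\alpha)$ are disjoint. Here $c=c(n)$ is so small that $B_{10c\ell_\alpha}(x_\alpha)$ is contained in a chart. Put $\cU=\bigcup B_\alpha$, and let $F_\alpha$ be the model surface at $x_\alpha$.

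By Lemma \ref{l:model}, the function $\ell$ is comparable to $\ell_\alpha$ on $B_{2R\ell_\alpha}(x_\alpha)$, with a constant $C_0(n)$. Hence the balls $B_{R\ell_\alpha}(x_\alpha)$ have bounded overlap. Define
\[
Q_\alpha=1+\Big(\fint_{B_{R\ell_\alpha}(x_\alpha)}h^2\Big)^{1/2},\qquad Q=\sum_\alpha Q_\alpha\,1_{B_{R\ell_\alpha}(x_\alpha)} .
\]
Then $\int Q^2\le CV$ by \eqref{e:h}.

Rescale so that $\ell_\alpha=1$. The model gives a local diffeomorphism $\Phi_\alpha$ from a ball in $\R^n$ to $M$ whose deck transformations are the elements of $\Gamma$. Apply Lemma \ref{l:curv}, with $c_a=0$, to the pullbacks of $g$ and $w$. The quantity $\omega$ of that lemma is small, and it is at most $C\ell_\alpha Q_\alpha$. Thus, in the original metric and on $B_{R\ell_\alpha/10}(x_\alpha)$,
\begin{equation}\label{e:local}
\sup|\nabla^2w|\le CQ_\alpha,\qquad \ell_\alpha^2\fint|\Rm|^2\le CQ_\alpha^2 .
\end{equation}

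\smallskip
\noindent\textbf{Step 1: the function $\varrho$.}
For a closed surface $\Sigma$, let $m(\Sigma)$ be the product of its area with the first nonzero eigenvalue of its Laplacian. This is scale invariant. For compact $F\in\cF$, we have $m(F)\to0$ as $\diam F\to\infty$. By compactness, there is $m_0>0$ with $m(F)\ge4m_0$ whenever $\diam F\le10^3$. Choose $L\ge10^3$ such that $m(F)<m_0/2$ whenever $\diam F\ge L/(2C_0)$, and put $R=10^3L$.

Let $\eta$ be a smooth function with values in $[0,1]$, equal to $1$ on $[0,m_0]$ and to $0$ on $[2m_0,\infty)$. If $\diam F_\alpha\le L$, then for $x\in B_\alpha$ the component $\Sigma_x$ of the level set through $x$ is a closed surface which, after rescaling, is $C^1$-close to $F_\alpha$. In this case put $\varrho(x)=\eta(m(\Sigma_x))$. If $\diam F_\alpha>L$, put $\varrho=1$ on $B_\alpha$. By the choice of $L$, these definitions agree on overlaps.

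Clearly $\nabla^v\varrho=0$. Under horizontal displacement, the metric of $\Sigma_x$ changes at a rate bounded by its second fundamental form. By \eqref{e:local} and the min-max principle, $|\nabla\varrho|\le CQ$. This proves (1).

\smallskip
\noindent\textbf{Step 2: the field $Y_0$.}
Near $\operatorname{supp}(1-\varrho)$, the surface $\Sigma_x$ is a torus or a Klein bottle. So $\int_{\Sigma_x}K=0$, and we can solve $\Delta_{\Sigma_x}z=K$. Put $Y_0=\nabla^vz$. The first eigenvalue of $\Sigma_x$ is at least $C^{-1}\ell_\alpha^{-2}$, so
\[
\int_{\Sigma_x}|Y_0|^2\le C\ell_\alpha^2\int_{\Sigma_x}K^2 .
\]
Integrate over the level surfaces meeting $B_\alpha$, and use the Gauss equation, \eqref{e:local} and the smallness of $\omega$. This gives $\int_{B_\alpha}|Y_0|^2\le CQ_\alpha^2\ell_\alpha^n$. Summing over $\alpha$ proves (3).

\smallskip
\noindent\textbf{Step 3: local Killing fields.}
Suppose that $B_\alpha$ meets $\operatorname{supp}\varrho$, and rescale so that $\ell_\alpha=1$. Then $\diam F_\alpha>10^3$. Hence all translations in $\Gamma$ of length at most $100$ are powers of a single one, $\gamma$, which is unique up to inversion. Let $x=(x^1,\dots,x^n)$ satisfy \eqref{e:affine} on the ball of radius $50$ in the domain of $\Phi_\alpha$. Define
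\begin{equation}\label{e:X}
X=\sum_i\big(x^i\circ\gamma-x^i\circ\gamma^{-1}\big)\nabla x^i .
\end{equation}
This field is close to twice the translation vector of $\gamma$, so $|X|$ is bounded above and below.

A function with bounded gradient and Hessian $O(\omega)$ differs from an affine function of $x$ by $O(\omega)$ in $C^2$. Since $\gamma$ is an isometry, it follows that
\[
x\circ\gamma=Ax+b+O(\omega),\qquad x\circ\gamma^{-1}=A^t(x-b)+O(\omega)
\]
in $C^2$, for some $A\in O(n)$ and $b\in\R^n$. The matrix $A-A^t$ is antisymmetric. Therefore
\begin{equation}\label{e:Killing}
\text{the symmetric part of $\nabla X$ is $O(\omega)$.}
\end{equation}
The map $w$ is also affine in $x$ up to $O(\omega)$, and it is invariant under $\gamma$. Hence $\la X,\nabla w\ra=O(\omega)$ in $C^1$. So $X$ differs from its vertical part $X^v$ by $O(\omega)$ in $C^1$.

Put $T_\alpha=X^v/|X^v|$, and regard it as a field on $B_\alpha$ by choosing a lift. By \eqref{e:Killing},
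\[
\la\nabla_{T'}T_\alpha,T'\ra=O(\omega),\qquad
\la\nabla_ZT_\alpha,T'\ra=-\la\nabla_{T'}T_\alpha,Z\ra+O(\omega)=O(\omega).
\]
The last equality holds because $\la\nabla_{T'}T_\alpha,Z\ra$ is a component of the second fundamental form of the level surface.

\smallskip
\noindent\textbf{Step 4: patching.}
If $\tilde x$ is a second system satisfying \eqref{e:affine}, then $\tilde x=Bx+b'+O(\omega)$ in $C^2$, with $B\in O(n)$. So replacing $x$ by $\tilde x$ changes \eqref{e:X} by $O(\omega)$ in $C^1$. Replacing $\gamma$ by $\gamma^{-1}$ changes its sign.

Now let $B_\alpha$ and $B_\beta$ meet. Near lifts of a common point, $\Phi_\alpha$ and $\Phi_\beta$ differ by an isometry of the pulled back metrics. This isometry identifies $\gamma_\alpha$ with $\gamma_\beta^{\pm1}$, since each is the shortest nontrivial deck transformation which is $C^1$-close to a translation. Hence, in the original metric and for a suitable choice of sign,
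\[
\ell_\alpha^{-1}|T_\alpha\mp T_\beta|+|\nabla(T_\alpha\mp T_\beta)|\le C(Q_\alpha+Q_\beta).
\]
The same comparison holds on slightly larger balls. Combine the fields $T_\alpha$, with locally consistent signs, by a partition of unity with gradients $O(\ell_\alpha^{-1})$, and normalize. The resulting line field satisfies $|\nabla(T\mp T_\alpha)|\le CQ$ on $B_\alpha$. With Step 3, this proves \eqref{e:T}.
\end{proof}

\section{Proof of the $\epsilon$-regularity Theorem}\label{s:eps}

We keep the notation of Section \ref{s:level} and fix $\epsilon_0$ as in Proposition \ref{p:local}. For functions on a subset of $\cU$, we write $a\simeq b$ if $\int|a-b|=o(V)$. By \eqref{e:h} and the Cauchy--Schwarz inequality,
\begin{equation}\label{e:negligible}
h^2\simeq0,\qquad hQ\simeq0,\qquad (1-\varrho)h|Y_0|\simeq0,\qquad|\Ric|\simeq0 .
\end{equation}

\subsection{Two divergence identities}

Let $\II$ be the second fundamental form of the level surfaces and $H=\tr\II$. Let $H^\perp$ be the vertical part of $\sum_b\nabla_{e_b}e_b$, where $e_b$ is an orthonormal horizontal frame. For vertical $X,X'$ we have $\la\II(X,X'),\nabla w^a\ra=-\nabla^2w^a(X,X')$. Hence
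\begin{equation}\label{e:II}
\II=\tfrac12H\,g|_\cV+O(h),\qquad\la H,\nabla u^a\ra=O(h),\qquad\la H,\nabla f\ra=-2+O(h).
\end{equation}
If $Z,Z'$ are unit horizontal fields, the vertical part of $\nabla_ZZ'$ is a combination of mixed components of $\nabla^2u$ and $\nabla^2f-g$. It is therefore $O(h)$. In particular $H^\perp=O(h)$.

For vertical $X$, both $\la H^\perp,X\ra$ and $\frac12X(\log\det G)$ are equal to $G^{ab}\nabla^2w^a(\nabla w^b,X)$. Since $s$ is constant on level surfaces, this gives the first of the formulas
\begin{equation}\label{e:Hperp}
\nabla^vJ=2JH^\perp,\qquad\dv^vX=\dv X+\la X,H^\perp\ra .
\end{equation}
The second follows from the definition of $H^\perp$.

For a unit vertical field $T$, put
\[
Y_T=\nabla^v_TT-(\dv^vT)\,T .
\]
This does not depend on the sign of $T$, and $\dv^vY_T=K$. Since $\nabla^v\varrho=0$, the field
\[
Y=\varrho\,Y_T+(1-\varrho)Y_0
\]
is defined on all of $\cU$ and satisfies $\dv^vY=K$.

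\begin{proposition}\label{p:identities}
There are locally Lipschitz vector fields $E_1,E_2$ on $\cU$, with $|E_1|+|E_2|\le Ch$, such that
\begin{align}
\la Y,H^\perp\ra&\simeq\dv E_1,\label{e:id1}\\
\dv\big(Y+\tfrac12H+E_2\big)&\simeq0 .\label{e:id2}
\end{align}
\end{proposition}

\begin{proof}
Let $K_{\rm mix}$ be the sum of the sectional curvatures of the planes spanned by one vertical and one horizontal vector of an adapted orthonormal frame. Walczak's formula \cite{Wa} reads
\[
K_{\rm mix}=\dv(H+H^\perp)+|H|^2-|\II|^2+O(h^2),
\]
where the last term is a quadratic expression in the vertical parts of $\nabla_{e_b}e_c$. We also have
\[
\tr_\cV\Ric=2\sec(\cV)+K_{\rm mix},\qquad K=\sec(\cV)+\tfrac12(|H|^2-|\II|^2).
\]
Combining these gives $K\simeq-\frac12\dv(H+H^\perp)$. By \eqref{e:Hperp},
\begin{equation}\label{e:first}
\dv\big(Y+\tfrac12H+\tfrac12H^\perp\big)+\la Y,H^\perp\ra\simeq0 .
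\end{equation}
The same relation holds with $Y_T$ in place of $Y$ on $\{\varrho>0\}$.

The second identity comes from the Ricci formula
\begin{equation}\label{e:ricci}
\Ric(T,T)=\dv\big(\nabla_TT-(\dv T)T\big)+(\dv T)^2-\tr(\nabla T\circ\nabla T).
\end{equation}
By \eqref{e:Hperp} and \eqref{e:II},
\[
\nabla_TT-(\dv T)T=Y_T+\II(T,T)+\la T,H^\perp\ra T=Y_T+\tfrac12H+E_T,\qquad|E_T|\le Ch .
\]
To estimate the quadratic terms, put $m_{ij}=\la\nabla_{e_i}T,e_j\ra$ in the frame $T,T',e_b$. These terms equal
\[
\sum_{i\ne j}(m_{ii}m_{jj}-m_{ij}m_{ji}).
\]
Since $|T|=1$, every summand in which one of the indices is $T$ vanishes. In particular, the uncontrolled geodesic curvature does not occur. Among the remaining entries, $m_{bc}$ is $O(h)$, and $m_{T'b}=\la\II(T',T),e_b\ra$ is $O(h)$ by \eqref{e:II}. The entries $m_{T'T'}$ and $m_{bT'}$ are $O(Q)$ by \eqref{e:T}. Thus the sum is $O(hQ+h^2)$, and \eqref{e:ricci} becomes
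\begin{equation}\label{e:second}
\dv\big(Y_T+\tfrac12H+E_T\big)\simeq0\qquad\text{on }\{\varrho>0\}.
\end{equation}

Subtracting \eqref{e:second} from the version of \eqref{e:first} for $Y_T$ yields
\[
\la Y_T,H^\perp\ra\simeq\dv\big(E_T-\tfrac12H^\perp\big).
\]
Multiply by $\varrho$. Since $|\nabla\varrho|\le CQ$ and $H^\perp=O(h)$, we see from \eqref{e:negligible} that \eqref{e:id1} holds with $E_1=\varrho(E_T-\frac12H^\perp)$. Then \eqref{e:id2} follows from \eqref{e:first}, with $E_2=E_1+\frac12H^\perp$.
\end{proof}

\subsection{The test function}

Our test function is a product of three factors.

The first factor is a function of $w$. Let $\alpha(u)\ge0$ be a cutoff function, equal to $1$ for $|u|\le1/2$ and to $0$ for $|u|\ge1$. Let $\beta(s)$ be smooth and nonincreasing, equal to $1$ for $s\le1/2$ and to $0$ for $s\ge1$. Put
\[
\zeta=-\alpha(u)\beta'(s)\ge0 .
\]
We regard functions of $(u,s)$ as functions on $B_3(p)$, and denote partial derivatives by subscripts. Since $|u|^2+s=2f$, both $\alpha\beta$ and $\zeta$ are supported in $B_2(p)$.

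\begin{lemma}\label{l:zeta}
There is $c>0$ such that $\int\zeta_s\le-cV$ for large $j$.
\end{lemma}

\begin{proof}
From the form of $G_0$,
\[
\Delta s=6+O(h),\qquad|\nabla s|^2=4s+O(h),\qquad\la\nabla s,\nabla u^a\ra=O(h).
\]
So if $\Theta(u,s)$ is a fixed function supported in $B_2(p)$, integration of $\dv(\Theta\nabla s)$ gives
\[
\int(4s\Theta_s+6\Theta)=o(V).
\]
Take $\Theta=\alpha\beta$, which equals $1$ on a ball of definite radius about $p$. This gives $\int s\zeta\ge cV$. Now take $\Theta=\zeta/s$. This gives $\int\zeta_s=-\frac12\int\zeta/s+o(V)$. Since $1/2\le s\le1$ on the support of $\zeta$, the lemma follows.
\end{proof}

The second factor removes the exceptional points. By the Vitali lemma, there are finitely many exceptional points $y_i$ such that, with $r_i=\ell(y_i)/\epsilon_0$, the balls $B_{r_i}(y_i)$ are disjoint and the balls $B_{5r_i}(y_i)$ cover all exceptional points. By \eqref{e:exceptional} and \eqref{e:h},
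\begin{equation}\label{e:packing}
\sum_ir_i^{n-2}=o(V).
\end{equation}
Let $\psi_i$ be the cutoff function of $B_{5r_i}(y_i)$. Put $\varphi=\chi(\sum\psi_i^2)$, where $\chi$ is a smooth function with values in $[0,1]$, equal to $1$ at $0$ and to $0$ on $[1/2,\infty)$. Where $\sum\psi_i^2\le1$, the Cauchy--Schwarz inequality gives $|\nabla\sum\psi_i^2|^2\le4\sum|\nabla\psi_i|^2$. Therefore
\[
|\nabla\varphi|^2+|\nabla^2\varphi|\le C\sum_i\big(|\nabla\psi_i|^2+|\nabla^2\psi_i|\big).
\]
By \eqref{e:cutoff} and \eqref{e:packing},
\begin{equation}\label{e:phi}
\int\big(|1-\varphi|+|\nabla\varphi|^2+|\nabla^2\varphi|\big)=o(V).
\end{equation}

The third factor removes the region where $w$ degenerates. It is $\Psi=\Psi(J)$, where $\Psi$ is smooth, vanishes for $J\le1/2$, and equals $1$ for $J\ge3/4$. By \eqref{e:J},
\begin{equation}\label{e:Psi}
\int_\Omega\big(|1-\Psi|^2+|\nabla\Psi|^2\big)=o(V).
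\end{equation}

The product $\xi=\zeta\varphi\Psi$ has compact support consisting of good points, and $\int|\nabla\xi|^2\le CV$.

\subsection{Completion of the proof}

Multiply \eqref{e:id2} by $\xi$ and integrate by parts. The term containing $E_2$ is $o(V)$. Since $\zeta$ is a function of $w$, we have $\la\nabla\zeta,Y\ra=0$. Thus
\begin{equation}\label{e:three}
\frac12\int\la\nabla\xi,H\ra+\int\zeta\varphi\la\nabla\Psi,Y\ra+\int\zeta\Psi\la\nabla\varphi,Y\ra=o(V).
\end{equation}
We examine the three terms in turn.

\smallskip
\noindent\textbf{Claim 1.} $\frac12\int\la\nabla\xi,H\ra=-2\int\zeta_s+o(V)$.

By \eqref{e:II}, $|H|\le C(1+h)$. So by \eqref{e:phi} and \eqref{e:Psi}, the terms in which $\varphi$ or $\Psi$ is differentiated are $o(V)$. Also by \eqref{e:II},
\[
\la\nabla\zeta,H\ra=-4\zeta_s+O(h).
\]
Since $\int_\Omega|1-\varphi\Psi|=o(V)$, the claim follows.

\smallskip
\noindent\textbf{Claim 2.} $\int\zeta\varphi\la\nabla\Psi,Y\ra=o(V)$.

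The field $Y$ is vertical. By \eqref{e:Hperp}, the integral therefore equals
\[
\int\tilde\xi\,\la Y,H^\perp\ra,\qquad\tilde\xi=2\zeta\varphi J\Psi'(J).
\]
The function $\tilde\xi$ is bounded, has compact support in $\cU$, and satisfies $\int|\nabla\tilde\xi|^2\le CV$. By \eqref{e:id1}, the integral is $-\int\la\nabla\tilde\xi,E_1\ra+o(V)$, which is $o(V)$.

\smallskip
\noindent\textbf{Claim 3.} $\int\zeta\Psi\la\nabla\varphi,Y\ra=o(V)$.

The contribution of $(1-\varrho)Y_0$ is $o(V)$, by \eqref{e:phi} and part (3) of Proposition \ref{p:local}. For the contribution of $\varrho Y_T$, consider the field $W=\la\nabla\varphi,T\ra T$, which does not depend on the sign of $T$. We have
\[
\dv W=\nabla^2\varphi(T,T)+\la\nabla\varphi,\nabla_TT\ra+\la\nabla\varphi,T\ra\dv T .
\]
Now $\dv^vT=\la\nabla_{T'}T,T'\ra=O(Q)$, while $\II=O(1+h)$ and $H^\perp=O(h)$. It follows that
\[
\la\nabla\varphi,Y_T\ra=\dv W+O\big(|\nabla^2\varphi|+|\nabla\varphi|(Q+h)\big).
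\]
By \eqref{e:phi}, the error has integral $o(V)$ over $\{\varrho>0\}$. The field $\zeta\Psi\varrho W$ has compact support in the domain of $T$, and $\zeta$ and $\varrho$ are constant in the direction $T$. Hence
\[
\Big|\int\zeta\Psi\varrho\,\dv W\Big|\le C\int_\Omega|\nabla\Psi||\nabla\varphi|=o(V).
\]
This proves the claim.

\smallskip
The three claims and \eqref{e:three} give $\int\zeta_s=o(V)$. This contradicts Lemma \ref{l:zeta} and completes the proof of Theorem \ref{t:eps}. \qed

\section{Covering Arguments and Polynomial Estimates}\label{s:cover}

We now follow the scheme of quantitative stratification of Cheeger and Naber \cite{CN13}. The new point is that, by Theorem \ref{t:eps}, the thresholds are independent of $\rv$. The number of bad scales at a point is then $O(\log\rv^{-1})$, and each of them costs a bounded factor.

We say that $y$ is \emph{$\delta$-pinched at scale $r$} if $\cN(y,80r)-\cN(y,10r)<\delta$.

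\begin{lemma}\label{l:cover}
There exists $C_1=C_1(n)$ with the following property. For each $\gamma\le1/8$ there are $\delta>0$ and $r_0\le1/80$, depending on $n$ and $\gamma$, such that if \eqref{e:ric} holds and $r\le r_0$, then the set
\[
\{y\in B_r(x):\ y\text{ is $\delta$-pinched at scale $r$, and }r_h(y)<r\}
\]
contains at most $C_1\gamma^{4-n}$ points at mutual distances greater than $\gamma r/2$.
\end{lemma}

\begin{proof}
Rescale so that $r=1$. If $r_0$ is small, then $|\Ric|\le\delta$. In this proof, $o(1)$ refers to $\delta\to0$ with $\gamma$ fixed. Fix a point $y_0$ of the set. For each point $y$ of the set, Lemma \ref{l:cone}, applied at scale $4$, gives a function $f_y$ on $B_{32}(y)\supset B_{20}(y_0)$.

For two such points $y,z$, the function $f_y-f_z$ is harmonic and its Hessian is $o(1)$ in the $L^2$ average. By the Poincar\'e inequality, $|\nabla(f_y-f_z)|^2$ is close in the mean to a constant. On a small ball about $y$, \eqref{e:cone} shows that $\nabla f_y$ is small and that $|\nabla f_z|$ is close to $d(y,z)$, both on average. Hence
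\begin{equation}\label{e:isom}
\fint_{B_{10}(y_0)}\big||\nabla(f_y-f_z)|^2-d(y,z)^2\big|=o(1).
\end{equation}
Put $u_y=f_y-f_{y_0}$. Then $y\mapsto\nabla u_y$ preserves distances up to $o(1)$, as a map into the Hilbert space of vector fields on $B_{10}(y_0)$ with the averaged $L^2$ norm. By polarization, every $\la\nabla u_y,\nabla u_z\ra$ is close in the mean to a constant.

Suppose that there are $y_1,\dots,y_{n-3}$ such that each $\nabla u_{y_a}$ has distance at least $\gamma/10$ from the span of the preceding ones. The Gram--Schmidt process then gives an $o(1)$-splitting map $B_{10}(y_0)\to\R^{n-3}$. For small $\delta$, Theorem \ref{t:eps} gives $r_h(y_0)\ge1$, a contradiction.

Hence all the $\nabla u_y$ lie within $\gamma/10$ of a subspace of dimension at most $n-4$. They are bounded by \eqref{e:isom}, and the lemma follows by counting in that subspace.
\end{proof}

Given $\eta\in(0,1)$, enlarge $C_1$ so that every ball of radius $r\le1$ is covered by $C_1\gamma^{-n}$ balls of radius $\gamma r$. Fix $\gamma$ so that $2C_1\le\gamma^{-\eta}$, take $\delta$ and $r_0$ from Lemma \ref{l:cover}, and put $r_i=\gamma^ir_0$. Let $A(k,B)$ be the set of $y\in B_1(p)$ which have $r_h(y)<r_k$ and which fail to be $\delta$-pinched at no more than $B$ of the scales $r_0,\dots,r_{k-1}$.

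\begin{lemma}\label{l:count}
The set $A(k,B)$ is covered by $C(n,\eta)\,\gamma^{-4B}r_k^{4-n-\eta}$ balls of radius $r_k$.
\end{lemma}

\begin{proof}
Divide $A(k,B)$ into at most $2^k$ subsets, according to the set of scales at which a point is pinched. Cover one such subset by $C(n,\eta)$ balls of radius $r_0$, and refine the covering one scale at a time. At a pinched scale, Lemma \ref{l:cover} shows that the number of balls is multiplied by at most $C_1\gamma^{4-n}$. At any other scale it is multiplied by at most $C_1\gamma^{-n}$. The total is at most $C(2C_1)^k\gamma^{(4-n)k}\gamma^{-4B}$.
\end{proof}

\subsection{Proof of Theorem \ref{t:est}}

For $y\in B_1(p)$, volume comparison gives $\cN(y,1)\le\log\rv^{-1}+C(n)$. The intervals $(10r_i,80r_i)$ are disjoint. So $y$ fails to be pinched at no more than
\[
B=\delta^{-1}\big(\log\rv^{-1}+C(n)\big)
\]
scales. Since $\gamma$ and $\delta$ depend only on $n$ and $\eta$, we have $\gamma^{-4B}\le C\rv^{-N}$ with $N=N(n,\eta)$. By Lemma \ref{l:count} and doubling, for every $r\le1$ the set $\{y\in B_1(p):r_h(y)\le r\}$ is covered by
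\begin{equation}\label{e:number}
C\rv^{-N}r^{4-n-\eta}
\end{equation}
balls of radius $r$. Choose $\eta<4-2q$. Then \eqref{e:tube} follows.

By \eqref{e:number} and \eqref{e:chart}, the integral of $|\Rm|^q$ over $\{y\in B_1(p):r/2<r_h(y)\le r\}$ is at most $C\rv^{-N}r^{4-\eta-2q}$. The integral over $\{r_h>1\}$ is at most $C$. Sum over dyadic $r$ and divide by $\Vol(B_1(p))$. This proves \eqref{e:Lq}, with $N+1$ in place of $N$. \qed

\subsection{Proof of Theorem \ref{t:codim4}}

Define $\cN$ on $X$ by \eqref{e:N}, with $\nu$ in place of the volume. The differences $\cN(x,r)-\cN(x,r')$ do not depend on the normalization of the measure, and they converge under \eqref{e:limit}. If $x\in\cS$ and $x_j\to x$, then $r_h(x_j)\to0$. Hence Lemma \ref{l:cover}, applied to finite sets of points, passes to the limit. So Lemma \ref{l:count} holds for subsets of $\cS$, in any unit ball of $X$.

Suppose that $x\in\cS$ and $\dim_\nu(x)=n$. Then $\cN(x,1)-\cN(x,r_k)=o(k)$ along a subsequence. Hence $x\in A(k,\eta k)$ for infinitely many $k$. By Lemma \ref{l:count}, the set $A(k,\eta k)$ is covered by $Cr_k^{4-n-5\eta}$ balls of radius $r_k$. The $(n-4+6\eta)$-dimensional Hausdorff content of $\bigcup_{k\ge k_0}A(k,\eta k)$ is therefore at most $C\sum_{k\ge k_0}r_k^\eta$, which tends to zero as $k_0\to\infty$. Since $\eta$ is arbitrary, the theorem follows. \qed

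\section{The Endpoint Estimate in Dimension $4$}\label{s:four}

As in \cite{AC,CN15}, we separate a ball into a neck, on which the volume ratio is almost constant, and regions on which it has improved. In the collapsed setting a neck need not be smooth, and it may contain many points at which the curvature concentrates. We show that their contribution is controlled by the variation of the volume ratio along the neck.

Let $\delta_0>0$ be a small constant, to be chosen, and put $r_0=\sqrt{\delta_0}/10$. Define
\[
\cE(t)=\sup\int_{B_r(x)}|\Rm|^2 .
\]
The supremum is taken over all complete $4$-manifolds with $|\Ric|\le3$, and all balls with $r\le r_0$ such that
\begin{equation}\label{e:admissible}
\cN(y,r)\le t\qquad\text{for every }y\in B_{2r}(x).
\end{equation}
For $t<0$ put $\cE(t)=0$. By Theorem \ref{t:CN}, $\cE(t)$ is finite for each $t$. In this section, $C$ and $c$ denote universal constants which do not depend on $\delta_0$.

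\subsection{Annulus estimate}

\begin{lemma}\label{l:annulus}
Let $\rho\le r_0/20$, and suppose that $\cN(z,20\rho)\le t$ for all $z\in B_{4\rho}(y)$. Put
\[
\delta=\cN(y,20\rho)-\cN(y,10\rho)+3\rho^2 .
\]
If $\delta$ is smaller than a universal constant, then
\begin{equation}\label{e:annulus}
\int_{B_{2\rho}(y)\setminus B_\rho(y)}|\Rm|^2\le C\delta e^{Ct}+C\delta^{-1/2}\,\cE\big(t-c\log\delta^{-1}\big).
\end{equation}
\end{lemma}

\begin{proof}
Measure lengths in units of $\rho$, so that $|\Ric|\le\delta$. Let $f$ be given by Lemma \ref{l:cone} at $y$, and let $\epsilon$ be the constant of Theorem \ref{t:eps}. Consider a point $z$ with $1/2\le d(y,z)\le3$, and a radius $\sigma$ with $\delta^{1/8}\le\sigma\le\sigma_0$, where $\sigma_0$ is a small universal constant. By \eqref{e:cone} and volume comparison,
\begin{equation}\label{e:sub}
\fint_{B_{20\sigma}(z)}\Big(|\nabla^2f-g|^2+\big||\nabla f|^2-d(y,\cdot)^2\big|\Big)\le C\delta\sigma^{-4}\le C\delta^{1/2}.
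\end{equation}
Let $\tilde f$ be the harmonic function on $B_{20\sigma}(z)$ with the boundary values of $f$. Then $\fint|\nabla(f-\tilde f)|^2\le C\sigma^2$. So $|\nabla\tilde f|^2$ is within $C\sigma$ of $d(y,z)^2$ in the mean. By Bochner's formula and a cutoff function, $\tilde f/d(y,z)$ is an $\epsilon$-splitting function on $B_{10\sigma}(z)$, provided $\sigma_0$ is small.

Since $n-3=1$, Theorem \ref{t:eps} shows that either $r_h(z)\ge\sigma$ or $\cN(z,20\sigma)-\cN(z,10\sigma)>\epsilon$. Apply this at the scales $\sigma,2\sigma,4\sigma,\dots$ up to $\sigma_0$. We obtain
\begin{equation}\label{e:drop}
r_h(z)<\sigma\quad\Longrightarrow\quad0\le\cN(z,\sigma)\le t-\epsilon\log_2(\sigma_0/\sigma).
\end{equation}
Put $\sigma_*=2^{-1-t/\epsilon}\sigma_0$. There are two cases.

Suppose first that $\delta^{1/8}\le\sigma_*$. Then \eqref{e:drop} gives $r_h\ge\sigma_*$ throughout the annulus. By \eqref{e:sub} and Schauder estimates, $|\nabla f|$ is bounded below there. Apply Lemma \ref{l:curv} to the single function $f$, with the tensor $\nabla^2f-g$, on balls of radius $c\sigma_*$ with bounded overlap. Summing and using \eqref{e:cone}, we find that the left side of \eqref{e:annulus} is at most
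\[
C\sigma_*^{-2}\int_{B_8(y)}|\nabla^2f-g|^2+C\delta^2\le C\delta e^{Ct}.
\]

Suppose next that $\sigma=\delta^{1/8}>\sigma_*$. Cover the annulus by $C\sigma^{-4}=C\delta^{-1/2}$ balls of radius $\sigma/10$. If the double of such a ball contains a point with $r_h\ge\sigma$, then the ball contributes at most $C$, by \eqref{e:chart}. The total contribution of these balls is at most
\[
C\delta^{-1/2}\le C\delta\sigma_*^{-12}\le C\delta e^{Ct}.
\]
By \eqref{e:drop}, every other ball satisfies \eqref{e:admissible} with $t$ replaced by $t-c\log\delta^{-1}$, where $c=\epsilon/16$. These balls give the second term in \eqref{e:annulus}.
\end{proof}

\subsection{Proof of Theorem \ref{t:four}}

We show that $\cE(t)\le Ae^{Nt}$ for suitable universal $A\ge1$ and $N$. Taking $A\ge\cE(1)$ gives this for $t\le1$. Arguing by induction in steps of length $\delta_0$, let $t>1$ and assume the bound up to $t-\delta_0$.

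Let $B_r(x)$ satisfy \eqref{e:admissible}. Cover it by $C$ balls $B_{r'}(z)$, where $z\in B_r(x)$ and $r'=r/1000$, and fix one of them. If $\cN(\cdot,r')\le t-\delta_0$ on $B_{2r'}(z)$, then this ball contributes at most $\cE(t-\delta_0)$. Otherwise, let $\rho_0\in(0,r']$ be the smallest radius for which some $y\in\overline{B_{4r'}(z)}$ has
\[
\cN(y,\rho_0)\ge t-\delta_0 .
\]
The set $B_{\rho_0}(y)\cap B_{r'}(z)$ is covered by $C$ balls of radius $\rho_0/2$ centered in $B_{r'}(z)$. By the minimality of $\rho_0$, each of them contributes at most $\cE(t-\delta_0)$.

The rest of $B_{r'}(z)$ is covered by the annuli $B_{2\rho_i}(y)\setminus B_{\rho_i}(y)$, where $\rho_i=2^i\rho_0\le5r'$. Let $\delta^{(i)}$ be the corresponding quantities in Lemma \ref{l:annulus}. Since $\cN(y,\cdot)$ takes values in $[t-\delta_0,t]$ on the interval $[\rho_0,r]$, we have
\[
\sum_i\delta^{(i)}\le2\delta_0 .
\]
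If $\delta_0$ is small, then Lemma \ref{l:annulus} applies to each annulus and $c\log(1/\delta^{(i)})\ge\delta_0$. If also $N\ge2/c$, the induction hypothesis bounds the contribution of the $i$th annulus by
\[
C\delta^{(i)}e^{Ct}+CA\,(\delta^{(i)})^{cN-1/2}e^{Nt}\le C\delta^{(i)}\big(e^{Ct}+Ae^{Nt}\big).
\]
Adding all the contributions, we obtain
\[
\cE(t)\le Ce^{-N\delta_0}Ae^{Nt}+C\delta_0e^{Ct}+C\delta_0Ae^{Nt}.
\]
First fix $\delta_0$ so that $C\delta_0\le1/3$. Then choose $N\ge\max(C,2/c)$ so that $Ce^{-N\delta_0}\le1/3$. This gives $\cE(t)\le Ae^{Nt}$ and completes the induction.

Finally, $B_1(p)$ is covered by a universal number of balls of radius $r_0$, which satisfy \eqref{e:admissible} with $t=\log\rv^{-1}+C$. The theorem follows. \qed

\subsection{Proof of Corollary \ref{c:four}}

In (1) we may pass to the orientation cover. Then $M$ is covered by $C(D)$ unit balls, each of volume at least $C(D)^{-1}\Vol(M)$. By Theorem \ref{t:four} and the Chern--Gauss--Bonnet formula, $|\chi(M)|\le C(D)\Vol(M)^{-N}$. Gromov's estimate \cite{Gr} gives $b_1(M)\le C(D)$, and $b_2=\chi-2+2b_1$.

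The inequality in (2) follows from Theorem \ref{t:four} by rescaling. Polynomial growth follows since $\Vol(B_r(p))\ge\Vol(B_1(p))$ for $r\ge1$.

For (3), let $r\to\infty$ in (2) and use the formula $\chi(M)=\frac1{32\pi^2}\int_M|\Rm|^2+|\Gamma|^{-1}$. \qed

\section{Open Questions}\label{s:open}

The exponent in Theorem \ref{t:four} is at least $1$ by Example \ref{x:ale}, and our proof gives no numerical upper bound for it.

\begin{question}
What is the best exponent in Theorem \ref{t:four}? Is the Euler characteristic of a Ricci flat ALE $4$-manifold bounded by a linear function of $|\Gamma|$?
\end{question}

In higher dimensions, one would like to combine Theorem \ref{t:est} with the endpoint estimate of \cite{JN}. This appears to require a version of the neck analysis of that paper for necks modeled on $\R^{n-4}\times\R^4/\Gamma$, with constants that are polynomial in $|\Gamma|$.

\begin{question}
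Does \eqref{e:Lq} hold for $q=2$ when $n>4$?
\end{question}

\begin{thebibliography}{CC97}

\bibitem[An90]{An90} M. T. Anderson, \emph{Convergence and rigidity of manifolds under Ricci curvature bounds}, Invent. Math. 102 (1990), 429--445.

\bibitem[An92]{An92} M. T. Anderson, \emph{Hausdorff perturbations of Ricci-flat manifolds and the splitting theorem}, Duke Math. J. 68 (1992), 67--82.

\bibitem[An94]{An94} M. T. Anderson, \emph{Einstein metrics and metrics with bounds on Ricci curvature}, Proceedings of the International Congress of Mathematicians (Z\"urich, 1994), Birkh\"auser, 1995.

\bibitem[AC]{AC} M. T. Anderson and J. Cheeger, \emph{Diffeomorphism finiteness for manifolds with Ricci curvature and $L^{n/2}$-norm of curvature bounded}, Geom. Funct. Anal. 1 (1991), 231--252.

\bibitem[CC96]{CC96} J. Cheeger and T. H. Colding, \emph{Lower bounds on Ricci curvature and the almost rigidity of warped products}, Ann. of Math. 144 (1996), 189--237.

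\bibitem[CC97]{CC97} J. Cheeger and T. H. Colding, \emph{On the structure of spaces with Ricci curvature bounded below. I}, J. Differential Geom. 46 (1997), 406--480.

\bibitem[CCT]{CCT} J. Cheeger, T. H. Colding and G. Tian, \emph{On the singularities of spaces with bounded Ricci curvature}, Geom. Funct. Anal. 12 (2002), 873--914.

\bibitem[CG]{CG} J. Cheeger and M. Gromov, \emph{Collapsing Riemannian manifolds while keeping their curvature bounded. I, II}, J. Differential Geom. 23 (1986), 309--346, and 32 (1990), 269--298.

\bibitem[CN13]{CN13} J. Cheeger and A. Naber, \emph{Lower bounds on Ricci curvature and quantitative behavior of singular sets}, Invent. Math. 191 (2013), 321--339.

\bibitem[CN15]{CN15} J. Cheeger and A. Naber, \emph{Regularity of Einstein manifolds and the codimension $4$ conjecture}, Ann. of Math. 182 (2015), 1093--1165.

\bibitem[CT]{CT} J. Cheeger and G. Tian, \emph{Curvature and injectivity radius estimates for Einstein $4$-manifolds}, J. Amer. Math. Soc. 19 (2006), 487--525.

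\bibitem[Gr]{Gr} M. Gromov, \emph{Metric structures for Riemannian and non-Riemannian spaces}, Birkh\"auser, 1999.

\bibitem[JN]{JN} W. Jiang and A. Naber, \emph{$L^2$ curvature bounds on manifolds with bounded Ricci curvature}, Ann. of Math. 193 (2021), 107--222.

\bibitem[Kr]{Kr} P. B. Kronheimer, \emph{The construction of ALE spaces as hyper-K\"ahler quotients}, J. Differential Geom. 29 (1989), 665--683.

\bibitem[NZ]{NZ} A. Naber and R. Zhang, \emph{Topology and $\epsilon$-regularity theorems on collapsed manifolds with Ricci curvature bounds}, Geom. Topol. 20 (2016), 2575--2664.

\bibitem[Oz]{Oz} T. Ozuch, \emph{Positive Einstein metrics on infinitely many four-manifolds}, arXiv:2610.08052.

\bibitem[St]{St} G. Stampacchia, \emph{Le probl\`eme de Dirichlet pour les \'equations elliptiques du second ordre \`a coefficients discontinus}, Ann. Inst. Fourier 15 (1965), 189--258.

\bibitem[Uh]{Uh} K. Uhlenbeck, \emph{Connections with $L^p$ bounds on curvature}, Comm. Math. Phys. 83 (1982), 31--42.

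\bibitem[Wa]{Wa} P. Walczak, \emph{An integral formula for a Riemannian manifold with two orthogonal complementary distributions}, Colloq. Math. 58 (1990), 243--252.

\end{thebibliography}

\end{document}
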